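\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hp}{\mathcal{H}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\dx}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The first Bloch band of a planar crystal and the no-fold condition for honeycomb bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The use of a Dirac cone for guiding waves depends on the band structure over the whole Brillouin zone. In this paper, we determine the global shape of the first band of every real scalar periodic elliptic operator in the plane. No symmetry, smallness or genericity is assumed, and the coefficients need only be bounded and measurable. Our main result is a two-dimensional analogue of Hill's theorem: below the top of the first band, the group velocity can vanish only at the four half-periods of the dual lattice. We deduce that the first band has a single local maximum up to sign, which is non-degenerate unless it lies at a half-period, and that the half-periods decide whether the first two bands overlap. Under three-fold symmetry, the maximum is always at the corners of the Brillouin zone, and the spectral no-fold condition is equivalent to one inequality between two eigenvalues. We then prove this inequality for high-contrast honeycomb crystals of Minnaert bubbles of arbitrary shape and size.
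\end{abstract}

\noindent\textbf{Mathematics Subject Classification.} 35P15, 35J15, 35B27, 05C10.

\noindent\textbf{Keywords.} Bloch band, band edge, honeycomb lattice, Dirac cone, no-fold condition, Minnaert resonance.

\section{Introduction}

Honeycomb crystals are used to guide waves along interfaces. One starts from a Dirac cone, opens it into a bandgap by breaking a symmetry, and joins two crystals that have been perturbed in opposite ways. Dirac cones have been established for Schr\"odinger operators \cite{FW,BC} and studied for high-contrast media \cite{CW,HLL}. For honeycomb crystals of bubbles, Ammari, Fitzpatrick, Hiltunen, Lee and Yu \cite{AFHLY} proved that the first two bands form a cone at a subwavelength frequency.

The existence of a cone is a local statement. A bandgap opens around it only if the bands stay away from the Dirac frequency in the rest of the Brillouin zone. This is the \emph{spectral no-fold condition}. Versions of it are hypotheses in the theory of edge states \cite{FLW1,DW}, including the recent work \cite{AQ} on bent interfaces. It is known for Schr\"odinger operators in the strong binding regime, where the bands converge to explicit functions \cite{FLW2}. Bubbles interact over long distances, and their bands have no such explicit limit.

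Behind this lies an older question: where can a band function have critical points? In one dimension, Hill's theorem says that they occur only at periodic and antiperiodic waves. In two dimensions, band edges are routinely computed along a few symmetry lines, although this can give wrong answers \cite{HKSW,MCDD}. The bottom of the first band is well understood \cite{KS,Ku}. For other edges, Filonov and Kachkovskiy \cite{FK} proved that the global extrema are isolated, and Tao and Yang \cite{TY} proved that gap edges are non-degenerate for generic potentials. Neither result locates the extrema. The closest results in that direction concern small potentials \cite{CdV}, the monotonicity of the first band for mirror-symmetric structures that are periodic in one direction \cite{HHN}, and graphs with one crossing edge per generator, for which local extrema are global \cite{BCCM}.

In this work, we answer the question for all energies up to the top of the first band, in every real scalar planar medium. We prove that a Bloch wave with zero mean flux, whose quasi-periodicity is not a half-period, has an energy that bounds the \emph{entire} first band from above (Theorem \ref{thm:main}). It follows that the first band has only one local maximum up to sign (Theorem \ref{thm:band}). In a medium with three-fold symmetry, the maximum is at the corners $\pm K$ of the Brillouin zone. The no-fold condition at that energy holds exactly when $\lambda_2(M)>\lambda_1(K)$, where $M$ is the midpoint of a side of the zone (Theorem \ref{thm:hex}). Finally, we verify this inequality for the bubbly crystals of \cite{AFHLY}, whatever the shape and size of the bubbles (Theorem \ref{thm:bubble}).

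The proof is topological rather than perturbative. A counterexample would produce a weighted graph on the torus, and we simplify this graph by local moves until Euler's formula gives a contradiction. The moves are in the spirit of the reduction of planar electrical networks \cite{CGV}. The statement itself was suggested by the maximality of the spectral curves of planar dimer models \cite{KOS}. No result from these two papers is used.

Section \ref{sec:setup} sets up the problem and collects the known results that we need. Section \ref{sec:net} treats graphs on the torus, and Section \ref{sec:main} contains the main theorem. Its consequences for the band structure are derived in Section \ref{sec:band} and applied to bubbles in Section \ref{sec:bubble}. Section \ref{sec:conclusion} lists some questions that remain open.

\section{Problem statement and preliminaries}\label{sec:setup}

In this section, we define the class of media, the notion of a critical point, and the bubbly honeycomb crystal.

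\subsection{Problem formulation}

Let $\Lambda\subset\R^2$ be any lattice, with unit cell $Y$ and dual lattice $\Lambda^*$. We write $\T=\R^2/\Lambda$ and $Y^*=\R^2/\Lambda^*$. The four \emph{half-periods} form the set
$$\Hp=\{\alpha\in Y^*:2\alpha=0\}.$$
A \emph{medium} consists of real, bounded, measurable, $\Lambda$-periodic coefficients
$$\A=\begin{pmatrix}V&b^{\top}\\ b&A\end{pmatrix}\quad\text{and}\quad m,$$
where the symmetric $2\times2$ matrix $A$ and the scalar $m$ are uniformly positive. With $\D u=(u,\nabla u)$, we set
$$Q(u,v)=\int_Y\A\,\D u\cdot\overline{\D v}\dx x,\qquad \langle u,v\rangle=\int_Ym\,u\bar v\dx x,\qquad Q_E=Q-E\langle\cdot,\cdot\rangle,$$
and $Q(u)=Q(u,u)$. This covers Schr\"odinger operators, acoustic crystals, and both polarisations of planar photonic crystals with real coefficients. Orthogonality and normalisation refer to $\langle\cdot,\cdot\rangle$.

Let $H^1_\alpha$ be the space of $u\in H^1_{\rm loc}(\R^2)$ with $u(x+l)=e^{\iu\alpha\cdot l}u(x)$ for $l\in\Lambda$, with the norm of $H^1(Y)$. The eigenvalues $\lambda_1(\alpha)\le\lambda_2(\alpha)\le\dots$ of $Q$ on $H^1_\alpha$ are the \emph{band functions}, and the eigenfunctions are the \emph{Bloch waves}. The band functions are even and Lipschitz, and they vary continuously, uniformly in $\alpha$, with the coefficients in $L^\infty$. The minimum of $\lambda_1$ is attained at $0$, where it is a simple eigenvalue with a positive eigenfunction. We put
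$$E_*=\max_{Y^*}\lambda_1 .$$

A \emph{solution at energy $E$} is a function $z\in H^1_{\rm loc}(\R^2)$ such that
$$\int_{\R^2}\big(\A\,\D z\cdot\overline{\D\phi}-Emz\bar\phi\big)\dx x=0\qquad\text{for all }\phi\in C_c^\infty(\R^2).$$
Solutions are continuous. We use two further facts, which hold for measurable coefficients in the plane.
\begin{itemize}
\item[(F1)] A solution that vanishes on a non-empty open set vanishes identically \cite{Al}.
\item[(F2)] Let $\sigma$ be a bounded, symmetric, uniformly positive matrix field on a disk. Let $f$ be a non-constant real weak solution of $\nabla\cdot\sigma\nabla f=0$, and define its conjugate by $\nabla\tilde f=(\sigma\nabla f)^\perp$. Then $f+\iu\tilde f$ is quasiregular. In particular, $\nabla f\ne0$ almost everywhere, and $f+\iu\tilde f$ is quasiconformal on some smaller disk \cite[Chapters 5 and 16]{AIM}.
\end{itemize}

\subsection{Flux and critical points}\label{sec:flux}

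The \emph{flux} of $u\in H^1_\alpha$ is the vector
$$J(u)=2\Im\int_Y\bar u\,A\nabla u\dx x\in\R^2 .$$
For $\xi\in\R^2$, we have
\begin{equation}\label{eq:gauge}
Q(e^{\iu\xi\cdot x}u)=Q(u)+\xi\cdot J(u)+\int_Y(A\xi\cdot\xi)|u|^2\dx x .
\end{equation}
By analytic perturbation theory \cite[Chapter VII]{Ka}, the one-sided derivative of $\lambda_j$ at $\alpha$ in the direction $\xi$ equals $\xi\cdot J(u)$ for some normalised eigenfunction $u$ of $\lambda_j(\alpha)$. A simple eigenvalue is analytic, and its gradient, the group velocity, is $J(u)$.

We call $\alpha$ a \emph{critical point} of $\lambda_j$ if some eigenfunction of $\lambda_j(\alpha)$ has zero flux. For a simple eigenvalue this is the usual notion. Half-periods are always critical, since they admit real eigenfunctions.

By the Toeplitz--Hausdorff theorem, the fluxes of the normalised eigenfunctions form a compact convex set. Hence, if $\alpha$ is not critical, there is a vector $\xi$ such that
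\begin{equation}\label{eq:ascent}
\xi\cdot J(u)>0\quad\text{for every eigenfunction $u$ of }\lambda_j(\alpha).
\end{equation}
Then $\lambda_j$ increases in the direction $\xi$ and decreases in the direction $-\xi$. Thus all local extrema are critical points, including conical ones.

Suppose that $\lambda_j(\alpha)$ is simple and $\alpha$ is critical. Let $u_{\alpha+t\xi}$, with $\xi\neq0$, be an analytic family of normalised eigenfunctions, and let $u=u_\alpha$. Then $z=\partial_tu_{\alpha+t\xi}|_{t=0}$ is a solution at energy $\lambda_j(\alpha)$, of the form
\begin{equation}\label{eq:z}
z=\iu(\xi\cdot x)u+r,\qquad r\in H^1_\alpha,\quad\xi\ne0 .
\end{equation}
No function of this form belongs to $\operatorname{span}\{u,\bar u\}$, because its norms in $L^2(Y+l)$, $l\in\Lambda$, are unbounded.

\subsection{Bubbly honeycomb crystals and the capacitance matrix}\label{sec:cap}

We follow the notation of \cite{AFHLY}. The hexagonal lattice is generated by $l_{1,2}=a(\sqrt3/2,\pm1/2)$, and its dual basis satisfies $\alpha_i\cdot l_j=2\pi\delta_{ij}$. We put
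$$K=\frac{2\alpha_1+\alpha_2}{3},\qquad M=\frac{\alpha_1+\alpha_2}{2}.$$
The rotation $R$ by $-2\pi/3$ fixes exactly the points $0$ and $\pm K$ of $Y^*$. It permutes the three non-zero half-periods cyclically, and $M$ is one of them.

Let $Y_1$ be the triangle with vertices $0,l_1,l_2$ and centre $x_1$. Let $R_0$ be the rotation by $\pi$ about $x_0=(l_1+l_2)/2$, and put $Y_2=R_0Y_1$ and $Y=Y_1\cup Y_2$. The bubble $D_1$ is a connected $C^{1,s}$ domain whose closure lies in the interior of $Y_1$, and which is invariant under the rotation by $2\pi/3$ about $x_1$. We put $D_2=R_0D_1$ and $D=D_1\cup D_2$.

The medium is given by $A=\rho^{-1}I$, $m=\kappa^{-1}$, $b=0$ and $V=0$. Here $(\rho,\kappa)$ equals $(\rho_b,\kappa_b)$ in $D+\Lambda$ and $(\rho_0,\kappa_0)$ elsewhere. The frequencies are $\omega_j^\alpha=\lambda_j(\alpha)^{1/2}$. The contrast is $\delta=\rho_b/\rho_0$, and the wave speeds $\sqrt{\kappa_0/\rho_0}$ and $v_b=\sqrt{\kappa_b/\rho_b}$ are kept fixed.

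The quasi-periodic capacitance matrix is the Hermitian $2\times2$ matrix defined by
\begin{equation}\label{eq:cap}
\mathbf v^*C^\alpha\mathbf v=\min\Big\{\int_{Y\setminus D}|\nabla U|^2\dx x:\ U\in H^1_\alpha,\ U=\mathbf v_j\text{ on }D_j\Big\},\qquad\mathbf v\in\mathbb C^2 .
\end{equation}
Its eigenvalues are denoted by $\mu_1^\alpha\le\mu_2^\alpha$. We quote the following from \cite[Theorems 3.2 and 4.1, Proposition 3.4, Lemma 3.5]{AFHLY}.
\begin{itemize}
\item[(B1)] For fixed $\alpha\neq0$ and $j=1,2$, we have $\omega_j^\alpha=v_b\sqrt{\delta\mu_j^\alpha/|D_1|}+O(\delta)$.
\item[(B2)] For small $\delta$, the frequency $\omega^*=\omega_1^K$ has multiplicity exactly two, and
$$\omega_{1,2}^\alpha=\omega^*\mp\nu|\alpha-K|+o(|\alpha-K|).$$
The slope $\nu$ is non-zero for small $\delta$ if $\nabla_\alpha C_{12}^\alpha\ne0$ at $K$. This last condition holds if $D$ is symmetric about the common side of $Y_1$ and $Y_2$.
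\end{itemize}

\section{Networks on the torus}\label{sec:net}

In this section, we prove a discrete version of the main theorem.

A \emph{network} is a finite directed graph embedded in $\T$, with at least one vertex, together with weights $h_e\ge0$ on its edges and phases $\theta_x\in\R/2\pi\Z$ on the vertices of its lift to $\R^2$. Loops and multiple edges are allowed. We require that
\begin{itemize}
\item[(N1)] for some $\alpha$, we have $\theta_{x+l}=\theta_x+\alpha\cdot l$ for all $x$ and all $l\in\Lambda$;
\item[(N2)] each edge $e$, lifted to an edge from $x$ to $y$, has an \emph{angle} $w_e\in(0,\pi)$ with $\theta_y-\theta_x\equiv w_e$;
\item[(N3)] the real $1$-chain $\sum h_ee$ is a cycle that is homologous to zero in $\T$.
\end{itemize}
Condition (N3) means that there is a function $\psi$ on the faces, that is, on the components of the complement of the graph, whose jump across each edge $e$ is $h_e$.

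For a complex function $g$ on the lifted vertices, and for $\theta_x\not\equiv\theta_y$ modulo $\pi$, put
$$q_{xy}(g)=\frac{\cos(\theta_y-\theta_x)\,(|g_x|^2+|g_y|^2)-2\Re(g_x\bar g_y)}{\sin(\theta_y-\theta_x)}=-q_{yx}(g).$$
If $g$ is $\beta$-quasi-periodic and $e$ lifts to an edge from $x$ to $y$, then $q_e(g)=q_{xy}(g)$ does not depend on the lift. We define
$$N(g)=\sum_eh_e\,q_e(g).$$

\begin{prop}\label{prop:net}
For every network and every $\beta\in Y^*$, there is a $\beta$-quasi-periodic $g\ne0$ with $N(g)\le0$.
\end{prop}

\subsection{A preliminary identity}

Let $x\to y\to z$ be a directed path in the lift, with angles $w,w'$ such that $w+w'\ne\pi$. Comparing coefficients gives
\begin{equation}\label{eq:tri}
q_{xy}+q_{yz}-q_{xz}=\frac{|g_y\sin(w+w')-g_x\sin w'-g_z\sin w|^2}{\sin w\,\sin w'\,\sin(w+w')} .
\end{equation}

\begin{lemma}\label{lem:poly}
A closed directed path in the lift has at least three edges. If it has three, the sum of the $q_e$ along it is non-positive. If it has four, and no two consecutive angles add up to $\pi$, this sum vanishes whenever $g$ satisfies a certain single homogeneous linear equation.
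\end{lemma}

\begin{proof}
The angles add up to a positive multiple of $2\pi$. So there are at least three of them, and their sum is $2\pi$ if there are three or four. For a triangle, $w+w'\in(\pi,2\pi)$, and the sum of the $q_e$ is the left-hand side of \eqref{eq:tri}. For a quadrilateral $xyzt$, the sum is
$$(q_{xy}+q_{yz}-q_{xz})+(q_{zt}+q_{tx}-q_{zx}).$$
The two denominators given by \eqref{eq:tri} have opposite signs. The sum therefore has the form $|L(g)|^2-|L'(g)|^2$ with $L,L'$ linear, and it vanishes when $L(g)=L'(g)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:net}}

Fix $\beta$, and suppose that $N$ is positive definite for some network. This remains true after a small change of $\alpha$ and of the phases. We may therefore assume that the network is \emph{generic}, meaning that distinct lifted vertices have distinct phases modulo $\pi$. A generic network with $N$ positive definite will be called \emph{minimal} if it has the least possible number of edges.

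\medskip\noindent\emph{Step 1: properties of minimal networks.} A minimal network has no isolated vertices, since $N$ is definite. It also has the following properties.
\begin{itemize}
\item[(a)] All weights are positive. Otherwise we could delete an edge.
\item[(b)] No two distinct lifted edges have the same tail and the same head. Otherwise we could delete one and add its weight to the other.
\item[(c)] No closed directed path in the lift consists of three edges that are distinct in $\T$. Otherwise we could subtract the least of the three weights from all three, and delete an edge. This preserves (N3) and, by Lemma \ref{lem:poly}, does not decrease $N$.
\item[(d)] A vertex of degree two is the base of a loop.
\end{itemize}
To prove (d), let $y$ be a vertex of degree two that is not the base of a loop. By (N3), it lies on a path $x\to y\to z$ whose two edges have the same weight. Testing $N$ on a function supported on $y+\Lambda$ gives $\cot w+\cot w'>0$, so $w+w'<\pi$. Erase $y$ and join the two edges into one. By \eqref{eq:tri}, the new form is the minimum of $N$ over $g_y$. It is positive definite, which contradicts minimality.

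\medskip\noindent\emph{Step 2: sliding edges.} Suppose that two edge-ends which are consecutive in the cyclic order at a vertex $x$ are both outgoing. They belong to distinct edges $e$ and $e'$, which lift to $x\to y$ and $x\to z$. By (b) and genericity their angles differ, say $w_e<w_{e'}$.

Slide the tail of $e'$ along $e$. That is, replace $e'$ by an edge $e''$ from $y$ to $z$, which runs backwards beside $e$, on the side facing $e'$, and then follows $e'$. Give $e''$ the weight $h_{e'}$, and give $e$ the weight $h_e+h_{e'}$. The new graph is embedded, $e''$ has angle $w_{e'}-w_e\in(0,\pi)$, and (N3) is preserved. The form $N$ increases by
$$h_{e'}(q_{xy}+q_{yz}-q_{xz}),$$
which is non-negative by \eqref{eq:tri}. So the new network is again minimal. Two consecutive incoming ends are treated in the same way, with the directions reversed.

A slide creates no new value of $\psi$: the thin strip between $e$ and $e''$ takes the value of the face on the far side of $e'$. Hence the weights never exceed the initial value of $\max\psi-\min\psi$. Each slide increases their sum by at least the smallest initial weight. The process therefore stops. We obtain a minimal network in which incoming and outgoing ends alternate around every vertex.

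\medskip\noindent\emph{Step 3: Euler's formula.} Suppose that this network has a connected component which is not a single loop. By (d), all its vertices have degree at least four. Let it have $n_v$ vertices and $n_e$ edges. A thin neighbourhood $\Sigma\subset\T$ of the component is a surface of genus $\gamma\in\{0,1\}$ with $n_f$ boundary curves. Let $|f|$ be the number of edges along the boundary curve $f$. Since $n_v-n_e+n_f=2-2\gamma$, we have
\begin{equation}\label{eq:euler}
\sum_x(\deg x-4)+\sum_f(|f|-4)=8\gamma-8 .
\end{equation}
By alternation, each boundary curve follows all its edges forwards or all its edges backwards. It meets no edge twice, because $\partial\Sigma$ runs along the two sides of an edge in opposite directions. Lemma \ref{lem:poly} and (c) then give $|f|\ge4$ whenever $f$ is contractible in $\T$.

Disjoint non-contractible simple closed curves cut $\T$ into annuli, and $\Sigma$ is connected. Hence at most two boundary curves are non-contractible. The left-hand side of \eqref{eq:euler} is thus at least $-6$, which forces $\gamma=1$.

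The complement of $\Sigma$ now has Euler characteristic $n_f$ and at most $n_f$ components, so it consists of $n_f$ disks. Any other component of the graph would lie in a disk. By the argument just given it would be a contractible loop, and Lemma \ref{lem:poly} excludes this. By \eqref{eq:euler}, all vertices have degree four and all faces are quadrilaterals. In particular, $n_f=n_v$.

Normalise $\psi$ to vanish on one face. Then
$$N=\sum_f\pm\,\psi_f\sum_{e\subset f}q_e$$
involves at most $n_v-1$ quadrilaterals. By genericity and Lemma \ref{lem:poly}, $N$ vanishes on the solutions of $n_v-1$ homogeneous linear equations in $n_v$ unknowns. This is a contradiction.

\medskip\noindent\emph{Step 4: loops.} It remains to consider a disjoint union of loops. They are non-contractible by Lemma \ref{lem:poly}, so their homology classes are $\pm l$ for a single $l\in\Lambda$. Both signs occur, by (N3). Two loops of opposite classes have angles congruent to $\alpha\cdot l$ and $-\alpha\cdot l$. These cannot both lie in $(0,\pi)$. \qed

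\section{Bloch waves with vanishing flux}\label{sec:main}

In this section, we prove the main theorem. The lattice and the medium are arbitrary.

\begin{theorem}\label{thm:main}
Let $u\in H^1_\alpha$ be a Bloch wave of energy $E$, with $\alpha\notin\Hp$ and $J(u)=0$. Then there is $c>0$ such that
\begin{equation}\label{eq:main}
\lambda_1(\beta)\le E-c\operatorname{dist}\big(\beta,\{\alpha,-\alpha\}\big)^2\qquad\text{for all }\beta\in Y^*.
\end{equation}
\end{theorem}

We first obtain \eqref{eq:main} with $c=0$ from Proposition \ref{prop:net}. We then apply this weaker inequality to a stiffer medium, in which $u$ is still a Bloch wave. Throughout the section, $u$, $\alpha$ and $E$ are as in the theorem, and $u$ is normalised.

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:rigid}
Let $z$ be a solution at energy $E$. Then $z\in\operatorname{span}\{u,\bar u\}$ if either of the following holds almost everywhere in $Y$:
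\begin{itemize}
\item[(i)] $\det(\D u,\D\bar u,\D z)=0$;
\item[(ii)] $\Re(\D z\otimes\D\bar u+\D\bar u\otimes\D z)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
After multiplying $u$ and $z$ by the same constant, we may assume that $p=\Re u$ has a positive lower bound on a disk $B\subset Y$. The quotient $g$ of any solution by $p$ satisfies $\nabla\cdot p^2A\nabla g=0$ in $B$. Put $f=\Im u/p$. If $f$ were constant, (F1) would make $u$ a multiple of a real function, and then $\alpha\in\Hp$. So (F2) applies. After shrinking $B$, the map $F=f+\iu\tilde f$ is quasiconformal on $B$.

In case (i), we may treat $\Re z$ and $\Im z$ separately, so assume that $z$ is real. With $g=z/p$, the hypothesis reads $\det(\nabla f,\nabla g)=0$. Thus $\nabla g=\mu\nabla f$ for a real measurable function $\mu$, and hence also $\nabla\tilde g=\mu\nabla\tilde f$. Quasiconformal changes of variables preserve $H^1_{\rm loc}$ and the chain rule. So $(g+\iu\tilde g)\circ F^{-1}$ is holomorphic with real derivative, and $\mu$ is constant. Therefore $z\in\operatorname{span}\{p,pf\}$ in $B$, and (F1) gives the claim.

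In case (ii), the first entry of the matrix gives $\Re(z\bar u)=0$. So $z=\iu\phi u$ in $B$, with $\phi$ real. The lower $2\times2$ block then reads
$$p^2(\nabla\phi\otimes\nabla f+\nabla f\otimes\nabla\phi)=0.$$
Since $\nabla f\ne0$ almost everywhere, $\phi$ is constant, and (F1) again gives the claim.
\end{proof}

We define the non-negative form
$$P(v)=\int_Y\frac{|\det(\D u,\D\bar u,\D v)|^2}{(1+|\D u|^2)^2}\dx x .$$
By Lemma \ref{lem:rigid}(i), a Bloch wave $v\in H^1_\beta$ of energy $E$ with $P(v)=0$ lies in $\operatorname{span}\{u,\bar u\}$. Since $\alpha\ne-\alpha$, either $\beta=\alpha$ and $v\in\mathbb Cu$, or $\beta=-\alpha$ and $v\in\mathbb C\bar u$.

\begin{lemma}\label{lem:stiff}
For every $\epsilon\ge0$, the form $Q+\epsilon P$ is that of a medium in which $u$ is a Bloch wave of energy $E$ with zero flux. For small $\epsilon>0$, the eigenvalue $E$ of this form on $H^1_\alpha$ is simple.
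\end{lemma}

\begin{proof}
The vector field $\mathbf n=\iu(\D u\times\D\bar u)/(1+|\D u|^2)$ is real, bounded and periodic, and $Q+\epsilon P$ has the matrix $\A+\epsilon\,\mathbf n\otimes\mathbf n$. Since $\mathbf n\cdot\D u=0$, the vector $\A\D u$ is unchanged. So $u$ still solves the equation. Its flux is also unchanged, since $J(u)$ consists of the last two components of $2\Im\int_Y\bar u\,\A\D u\dx x$.

Suppose that, for a sequence of positive $\epsilon_n\to0$, there are normalised eigenfunctions $v_n\perp u$ with eigenvalue $E$. A subsequence converges weakly in $H^1_\alpha$ to a normalised Bloch wave $v\perp u$ of the original medium, with energy $E$. Testing the equation for $v_n$ against $v$ gives $P(v_n,v)=0$. Hence $P(v)=0$ and $v\in\mathbb Cu$, a contradiction.
\end{proof}

The next lemma shows that the flux can be steered by changing the medium. Unique continuation is applied to \eqref{eq:z} for a similar purpose in \cite[Section 2]{TY}.

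\begin{lemma}\label{lem:steer}
Suppose that $E=\lambda_j(\alpha)$ is simple. There are smooth, real, symmetric, periodic matrix fields $\B_1,\B_2$ such that, for the media $\A_s=\A+s_1\B_1+s_2\B_2$, the map $s\mapsto\nabla_\alpha\lambda_j(\alpha;s)$ has an invertible differential at $s=0$.
\end{lemma}

\begin{proof}
The derivative of $\nabla_\alpha\lambda_j$ in the direction of a field $\B$ is linear in $\B$. If this linear map is not onto $\R^2$, its range is orthogonal to some $\xi\ne0$. Let $z$ be the corresponding solution \eqref{eq:z}. First-order perturbation theory gives, for every $\B$,
$$0=\partial_t\Big|_{t=0}\int_Y\B\,\D u_{\alpha+t\xi}\cdot\overline{\D u_{\alpha+t\xi}}\dx x=2\Re\int_Y\B\,\D z\cdot\D\bar u\dx x .$$
By Lemma \ref{lem:rigid}(ii), $z\in\operatorname{span}\{u,\bar u\}$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:weak}
We have $\lambda_1(\beta)\le E$ for all $\beta\in Y^*$.
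\end{lemma}

\begin{proof}
Suppose that $E<\lambda_1(\beta)$. Adding $\epsilon P$ does not decrease $\lambda_1(\beta)$. By Lemma \ref{lem:stiff}, we may therefore assume that, for some $j$,
\begin{equation}\label{eq:bad}
\alpha\notin\Hp,\qquad\lambda_j(\alpha)\text{ is simple},\qquad\nabla\lambda_j(\alpha)=0,\qquad\lambda_j(\alpha)<\lambda_1(\beta).
\end{equation}

\noindent\emph{Step 1: stability.} Given a medium satisfying \eqref{eq:bad}, take $\A_s$ from Lemma \ref{lem:steer}. For any sufficiently small $s_0>0$, the eigenvalue $\lambda_j(\alpha;s)$ is simple and less than $\lambda_1(\beta;s)$ on the disk $|s|\le s_0$. Moreover, its flux is non-zero on the circle $|s|=s_0$, with winding number $\pm1$. We use two approximations of this family, indexed by $n$:
\begin{itemize}
\item[(a)] $\A$ is replaced by a sequence of mollifications, and $\alpha_n=\alpha$;
\item[(b)] the forms are restricted to continuous piecewise affine functions on $n^{-1}\mathcal T$, where $\mathcal T$ is a $\Lambda$-periodic triangulation, and $\alpha$ is replaced by any sequence $\alpha_n\to\alpha$.
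\end{itemize}
Let $s^{(n)}\to s$ in the disk. In both cases, the forms are uniformly coercive up to an $L^2$ term, and they are lower semicontinuous along weakly convergent sequences in $H^1(Y)$. Every element of $H^1_\alpha$ or $H^1_\beta$ is a strong limit of admissible functions along which the forms converge. By the min-max principle and Rellich's theorem, each eigenvalue at $\alpha_n$ or at $\beta$ converges to the corresponding eigenvalue of $\A_s$. Normalised eigenfunctions converge along subsequences, and the convergence is strong in $H^1(Y)$ because their energies converge.

Hence, for large $n$ and all $|s|\le s_0$, the $j$th approximate eigenvalue at $\alpha_n$ is simple and lies below the first approximate eigenvalue at $\beta$. Its flux is continuous in $s$ and converges uniformly to $\nabla_\alpha\lambda_j(\alpha;s)$. By the winding number, it vanishes at some $s$ in the disk. The same is true of any continuous function of $s$ that differs from the flux by $o(1)$ uniformly.

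\medskip\noindent\emph{Step 2: reduction to an isotropic medium.} Approximation (a) gives a medium with smooth $\A$ that satisfies \eqref{eq:bad}. By the uniformisation theorem, the metric $A^{-1}$ on $\T$ is conformal to a flat metric. So a diffeomorphism onto another flat torus turns $A$ into a scalar multiple of the identity. It changes the quasi-periodicities by a linear isomorphism and preserves \eqref{eq:bad}. We may thus assume that $A$ is scalar, and we apply Step 1 afresh to this medium.

\medskip\noindent\emph{Step 3: finite elements.} There is a $\Lambda$-periodic triangulation $\mathcal T$ whose angles are all acute. Indeed, approximate a basis of $\Lambda$ by two vectors of a very fine equilateral lattice. The linear map sending these vectors to the basis is close to the identity, and we apply it to the equilateral triangulation. We use approximation (b) with this $\mathcal T$, choosing $\alpha_n$ so that
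\begin{equation}\label{eq:irr}
\alpha_n\cdot l\notin2\pi\Z\qquad\text{for all }l\in\Lambda\setminus\{0\}.
\end{equation}
For the rest of the proof, $E$ and $u=\sum u_x\phi_x$ denote the $j$th approximate eigenvalue and normalised eigenfunction of $\A_s$ at $\alpha_n$. Here $\phi_x$ is the hat function at the vertex $x$. For any quasi-periodic $v=\sum v_x\phi_x$, we have
$$Q_E(v)=\sum_xd_x|v_x|^2-2\sum_{xy}t_{xy}\Re(v_x\bar v_y).$$
The sums run over vertices and edges modulo $\Lambda$, the $d_x$ are real, and
$$t_{xy}=-\int_{\R^2}\big(\A_s\D\phi_x\cdot\D\phi_y-Em\phi_x\phi_y\big)\dx x .$$
Acuteness gives $\nabla\phi_x\cdot\nabla\phi_y\le-cn^2$ on each triangle containing the edge $xy$. The principal part of $\A_s$ is scalar up to $O(s_0)$, and the other terms of the integrand are $O(n)$. Hence $t_{xy}>0$ if $s_0$ is small and $n$ is large.

Define the discrete flux by
$$J_n=2\sum_{xy}t_{xy}\Im(\bar u_xu_y)\,(y-x).$$
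Take a unit cell made of mesh triangles, and let $I_n$ denote nodal interpolation. Computing triangle by triangle gives
$$\xi\cdot J_n=2\Im Q_E\big(u,I_n((\xi\cdot x)u)\big),\qquad\xi\cdot J(u)=2\Im Q_E\big(u,(\xi\cdot x)u\big).$$
On each triangle, the second derivatives of $(\xi\cdot x)u$ are $O(|\xi||\nabla u|)$. The interpolation estimate therefore gives $J_n-J(u)=O(1/n)$. By Step 1, we can fix $n$ and $s$ such that $J_n=0$ and $Q_E$ is positive definite on the $\beta$-quasi-periodic finite element space.

\medskip\noindent\emph{Step 4: the network.} Delete the vertices at which $u_x=0$, together with their edges. On the remaining vertices put $\theta_x=\arg u_x$. Orient each remaining edge $e=xy$ so that $\theta_y-\theta_x\equiv w_e\in[0,\pi]$, and put
$$h_e=t_{xy}|u_x||u_y|\sin w_e=t_{xy}\Im(\bar u_xu_y).$$
The eigenvalue equation gives $d_x|u_x|^2=\sum_yt_{xy}\bar u_xu_y$, where $y$ runs over the neighbours of $x$. Its imaginary part says that $\sum h_ee$ is a cycle. The homology class of this cycle is $J_n/2=0$. Its real part gives, for $\beta$-quasi-periodic $g$,
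\begin{equation}\label{eq:fem}
Q_E\Big(\sum_x|u_x|g_x\phi_x\Big)=\sum_{e=xy}t_{xy}|u_x||u_y|\Big(\cos w_e\,(|g_x|^2+|g_y|^2)-2\Re(g_x\bar g_y)\Big).
\end{equation}
This form is positive definite in $g$, and an edge with $0<w_e<\pi$ contributes $h_eq_e(g)$.

The edges with $w_e\in\{0,\pi\}$ have weight zero. Those with $w_e=\pi$ contribute non-positive terms, and we delete them. By \eqref{eq:irr}, no path of edges with $w_e=0$ joins a lifted vertex to one of its non-zero translates. We may therefore contract a spanning forest of these edges in $\T$ and delete the rest of them. This amounts to restricting \eqref{eq:fem} to functions with $g_x=g_y$ on all such edges. The result is a network for which $N$ is positive definite, contradicting Proposition \ref{prop:net}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $\eta(\beta)=E-\lambda_1(\beta)$, which is non-negative by Lemma \ref{lem:weak}. By Lemma \ref{lem:stiff}, we can also apply Lemma \ref{lem:weak} to $Q+P$. So for each $\beta$ there is a normalised $v_\beta\in H^1_\beta$ with
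\begin{equation}\label{eq:vb}
Q_E(v_\beta)+P(v_\beta)\le0 .
\end{equation}
These functions are bounded in $H^1(Y)$. The form $Q_{\lambda_1(\beta)}$ is non-negative on $H^1_\beta$, and \eqref{eq:vb} says that $Q_{\lambda_1(\beta)}(v_\beta)+P(v_\beta)\le\eta(\beta)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:res}
P(v_\beta)\le\eta(\beta),\qquad|Q_E(v_\beta,\phi)|\le C\eta(\beta)^{1/2}\|\phi\|_{H^1(Y)}\quad\text{for }\phi\in H^1_\beta .
\end{equation}
If $\eta(\beta)=0$, then $v_\beta$ is a Bloch wave of energy $E$ with $P(v_\beta)=0$, and so $\beta=\pm\alpha$.

Suppose that \eqref{eq:main} fails for every $c>0$. Since $\eta$ is even and continuous, we then have $\eta(\alpha)=0$, and there are points $\beta_n=\alpha+t_n\xi_n$ with
$$0<t_n\to0,\qquad|\xi_n|=1,\qquad\xi_n\to\xi,\qquad\eta(\beta_n)=o(t_n^2).$$
After adjusting phases, write
$$v_{\beta_n}=e^{\iu t_n\xi_n\cdot x}(c_nu+r_n),\qquad c_n\ge0,\quad r_n\in H^1_\alpha,\quad r_n\perp u .$$
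The form $Q_E+P$ is non-negative on $H^1_\alpha$ with kernel $\mathbb Cu$, so it is coercive on $u^\perp$. We insert \eqref{eq:gauge}, for the medium $Q+P$, into \eqref{eq:vb}. Since $u$ has zero flux in that medium,
$$0\ge c\|r_n\|_{H^1(Y)}^2-Ct_n\|r_n\|_{H^1(Y)}-Ct_n^2 .$$
Hence $\|r_n\|_{H^1(Y)}=O(t_n)$ and $c_n\to1$. Along a subsequence, the functions
$$z_n=\frac{v_{\beta_n}-c_nu}{t_n}$$
therefore converge weakly in $H^1_{\rm loc}(\R^2)$ to a function $z$ of the form \eqref{eq:z}.

Apply the second estimate in \eqref{eq:res} to $\sum_le^{\iu\beta_n\cdot l}\phi(\cdot-l)$, with $\phi\in C_c^\infty(\R^2)$, and divide by $t_n$. In the limit, we find that $z$ is a solution at energy $E$. The first estimate gives $P(z_n)=t_n^{-2}P(v_{\beta_n})\to0$, so $P(z)=0$. By Lemma \ref{lem:rigid}(i), $z\in\operatorname{span}\{u,\bar u\}$, which is impossible. \qed

\begin{remark}
The theorem is sharp, and it is specific to the plane. For $-\Delta$ and the hexagonal lattice, the wave $u=\sum_{k=0}^2e^{\iu R^kK\cdot x}$ has zero flux and energy $|K|^2=E_*$. The same function is a Bloch wave with zero flux for the lattice $\Lambda\times\Z$ in $\R^3$. There, the top of the first band is the larger number $|K|^2+\pi^2$.
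\end{remark}

\section{Global behaviour of the first band}\label{sec:band}

In this section, we apply Theorem \ref{thm:main}, first to general media and then to symmetric ones.

\subsection{General media}

\begin{theorem}\label{thm:band}
In every medium, there is $\alpha_*\in Y^*$ with the following properties.
\begin{itemize}
\item[(i)] The only local maxima of $\lambda_1$ are $\pm\alpha_*$, and its only local minimum is $0$.
\item[(ii)] If $\alpha\notin\Hp$ is a critical point of any $\lambda_j$ and $\lambda_j(\alpha)\le E_*$, then $\alpha=\pm\alpha_*$ and $\lambda_j(\alpha)=E_*$.
\item[(iii)] If $\alpha_*\notin\Hp$, then $\lambda_1(\beta)\le E_*-c\operatorname{dist}(\beta,\{\pm\alpha_*\})^2$ for some $c>0$. In particular, the Hessian at $\alpha_*$ is then negative definite whenever $\lambda_1(\alpha_*)$ is simple.
\item[(iv)] We have $\min_{Y^*}\lambda_2<E_*$ if and only if $\min_{\Hp}\lambda_2<E_*$. If $\min_\Hp\lambda_2>E_*$, then $\lambda_2(\beta)>E_*$ for all $\beta\ne\pm\alpha_*$.
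\end{itemize}
\end{theorem}

\begin{proof}
Let $\alpha_*$ be a global maximum point of $\lambda_1$. Part (ii) is \eqref{eq:main} with $\beta=\alpha_*$. Part (iii) is \eqref{eq:main} at the critical point $\alpha_*$. For (iv), note that a minimum point of $\lambda_2$ is critical. By (ii), it lies in $\Hp$ if $\min\lambda_2<E_*$, and in $\Hp\cup\{\pm\alpha_*\}$ if $\min\lambda_2=E_*$.

It remains to prove (i). By (ii), the critical set of $\lambda_1$ is the finite set $\Hp\cup\{\pm\alpha_*\}$. Hence all local extrema are strict, and they persist under small perturbations of the medium. It is therefore enough to prove (i) for a set of media that is dense in $L^\infty$.

We claim that the media in which $\lambda_1$ is simple and has a non-zero Hessian at every half-period form a dense set. Both properties are open, so we may treat one $\gamma\in\Hp$ at a time. Let $u$ be a real eigenfunction of $\lambda_1(\gamma)$, and put
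$$P'(v)=\int_Y\frac{|u\nabla v-v\nabla u|^2}{1+|\D u|^2}\dx x .$$
For $\epsilon\ge0$, the form $Q+\epsilon P'$ defines a medium in which $u$ is still a first eigenfunction. By (F1), a solution $v$ at the same energy with $P'(v)=0$ is a multiple of $u$. So $\lambda_1(\gamma;\epsilon)$ is simple for $\epsilon>0$. Fix $\xi\ne0$, and let $z$ be the solution \eqref{eq:z} for this medium. Then
$$\partial_\epsilon\lambda_1(\gamma+t\xi;\epsilon)=P'(u_{\gamma+t\xi})=t^2P'(z)+O(t^3),\qquad P'(z)>0 .$$
The Hessian in the direction $\xi$ is thus strictly increasing in $\epsilon$, and vanishes for at most one $\epsilon>0$. This proves the claim.

Consider now a medium in this dense set. A vector $\xi$ satisfying \eqref{eq:ascent} at a non-critical point of $\lambda_1$ also satisfies it at nearby points, by compactness of the normalised eigenfunctions. A partition of unity therefore gives a smooth vector field $X$ off the critical set that satisfies \eqref{eq:ascent} and equals $\nabla\lambda_1$ near $\Hp$. If $\alpha_*\notin\Hp$, we multiply $X$ by a positive factor so that it extends smoothly by zero to $\pm\alpha_*$.

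The function $\lambda_1$ increases strictly along the non-constant trajectories of $X$. So every local extremum is an asymptotically stable zero of $X$ or of $-X$. In the plane, such a zero has index $+1$ \cite[Section 52]{KZ}. At a half-period, the Hessian has rank at least one, so the index there is $-1$, $0$ or $1$ by the splitting lemma. By the Poincar\'e--Hopf theorem, the indices add up to zero, and the minimum at $0$ contributes $+1$.

If $\alpha_*\notin\Hp$, the points $\pm\alpha_*$ contribute $+2$. All three non-zero half-periods then have index $-1$, and none of them is an extremum. If $\alpha_*\in\Hp$, it contributes $+1$, and the two remaining half-periods have index $-1$. This proves (i).
\end{proof}

\subsection{Media with three-fold symmetry}

We now take the hexagonal lattice. A medium is \emph{$R$-invariant} if the map $u\mapsto u\circ R$ preserves $Q$ and $\langle\cdot,\cdot\rangle$ on quasi-periodic functions. We say that the \emph{no-fold condition} holds if no band function takes the value $\lambda_1(K)$ at a point other than $\pm K$.

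\begin{theorem}\label{thm:hex}
In every $R$-invariant medium, the following hold.
\begin{itemize}
\item[(i)] For some $c>0$, we have $\lambda_1(\beta)\le\lambda_1(K)-c\operatorname{dist}(\beta,\{\pm K\})^2$ on $Y^*$.
\item[(ii)] The no-fold condition holds if and only if $\lambda_2(M)>\lambda_1(K)$.
\item[(iii)] There is a bandgap between the first two bands if and only if
$$\min\{\lambda_2(K),\lambda_2(M)\}>\lambda_1(K).$$
\end{itemize}
\end{theorem}

The half-period $0$ does not appear in the statement because of the following lemma.

\begin{lemma}\label{lem:gamma}
In every $R$-invariant medium, $\lambda_2(0)>\lambda_1(K)$.
\end{lemma}

\begin{proof}
Let $W$ be the real eigenspace of $E=\lambda_2(0)$. Every non-zero $u\in W$ changes sign. We claim that some $u\in W$ has a nodal domain $\Omega\subset\R^2$ that is disjoint from all its non-zero translates.

Suppose not. Then, for each non-zero $u\in W$, both $\{u>0\}$ and $\{u<0\}$ contain non-contractible closed curves of $\T$. Disjoint curves have intersection number zero, so the homology classes of all these curves lie on one line $L(u)\subset\R^2$. This line is locally constant in $u$, because a curve on which $u$ is positive keeps this property under small perturbations. Since $R^3=I$, the function $u\circ R$ is not a negative multiple of $u$. Hence the segment from $u$ to $u\circ R$ avoids zero, and
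$$L(u)=L(u\circ R)=R^{-1}L(u).$$
No line is invariant under $R$, and the claim follows.

Let $\sigma=e^{\iu K\cdot l}$ on $\Omega+l$ for $l\in\Lambda$, and let $\sigma=0$ elsewhere. Since $u$ is continuous and vanishes on $\partial\Omega$, we have $\sigma u\in H^1_K$ and $\D(\sigma u)=\sigma\D u$. Therefore
$$Q_E(\sigma u)=Q_E(u,|\sigma|^2u)=0 .$$
The function $\sigma u$ vanishes on an open set, so it is not an eigenfunction, by (F1). Thus $\lambda_1(K)<E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hex}]
The band functions are invariant under $R$, so Theorem \ref{thm:band}(i) gives $R\alpha_*=\pm\alpha_*$. Since $R^3=I$, this implies $R\alpha_*=\alpha_*$. As $\alpha_*\ne0$, we obtain $\alpha_*=\pm K$, and (i) follows from Theorem \ref{thm:band}(iii).

If $\lambda_2(M)>\lambda_1(K)$, then $\min_\Hp\lambda_2>E_*$ by symmetry and Lemma \ref{lem:gamma}. The no-fold condition follows from (i) and Theorem \ref{thm:band}(iv). If $\lambda_2(M)\le\lambda_1(K)$, then Lemma \ref{lem:gamma} shows that $\lambda_2$ takes the value $\lambda_1(K)$ on the segment from $0$ to $M$. This proves (ii). The condition in (iii) is clearly necessary, and it is sufficient by Lemma \ref{lem:gamma} and Theorem \ref{thm:band}(iv).
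\end{proof}

\begin{remark}
If a medium on the square lattice is invariant under the rotation $R'$ by $\pi/2$, then $R'\alpha_*=\pm\alpha_*$ gives $\alpha_*=R'^2\alpha_*=-\alpha_*$. So $\alpha_*$ is a non-zero half-period fixed by $R'$. The only local maximum of the first band is then the corner of the Brillouin zone.
\end{remark}

\section{The no-fold condition for bubbly honeycomb crystals}\label{sec:bubble}

In this section, we return to the crystal of Section \ref{sec:cap}. It is $R$-invariant, so Theorem \ref{thm:hex} applies at every contrast. We now verify the inequality at $M$ when the contrast is high.

\begin{theorem}\label{thm:bubble}
For every bubble $D_1$ as in Section \ref{sec:cap}, there is $\delta_0>0$ such that, for $0<\delta<\delta_0$,
$$\omega_1^\alpha<\omega^*<\omega_2^\alpha\qquad\text{for all }\alpha\in Y^*\setminus\{\pm K\}.$$
At $\pm K$, the two bands meet in Dirac cones with non-zero slope.
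\end{theorem}

We use conformal invariance to replace the bubble by a member of an explicit one-parameter family, and then estimate the capacitance matrix by Fourier series.

\subsection{Preliminary lemmas}

Let $\zeta$ be the conformal map of $Y_1$ onto the unit disk with $\zeta(x_1)=0$ and $\zeta(x_0)=1$. By symmetry, it sends the three sides to the arcs
$$I_k=\{e^{\iu\varphi}:|\varphi-2\pi k/3|<\pi/3\},\qquad k=0,1,2.$$
For $\ell>0$, the \emph{model crystal} is the one with $D_1=\{|\zeta|<e^{-\ell}\}$. It has the mirror symmetry required in (B2).

\begin{lemma}\label{lem:conf}
For every bubble $D_1$, there is a model crystal that has the same matrix $C^\alpha$ for all $\alpha$.
\end{lemma}

\begin{proof}
Filling any holes in the bubbles does not change \eqref{eq:cap}. We may thus assume that $D_1$ is a Jordan domain, which contains $x_1$ by symmetry. Let $G$ be the group generated by $\Lambda$, $R$ and $R_0$. The quotient $\R^2/G$ is a Riemann sphere, with coordinate $(\zeta^3+\zeta^{-3})/2$. The quotient map is branched over $\infty$, $1$ and $-1$, which are the images of $x_1$, $x_0$ and $0$. The exterior of the bubbles projects onto a Jordan domain $\mathcal U$ containing $\pm1$.

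For the model crystal, this domain is the interior $\mathcal U_\ell$ of the ellipse with foci $\pm1$ and semi-axes $\cosh3\ell$ and $\sinh3\ell$. The hyperbolic distance between $\pm1$ in $\mathcal U_\ell$ is continuous in $\ell$. It tends to $\infty$ as $\ell\to0$, and to $0$ as $\ell\to\infty$. Choose $\ell$ so that it equals the corresponding distance in $\mathcal U$. There is then a conformal map $\mathcal U\to\mathcal U_\ell$ that fixes $1$ and $-1$.

By Carath\'eodory's theorem, this map extends to the closures. It then extends to an orientation-preserving homeomorphism of the sphere that also fixes $\infty$. Such a homeomorphism is isotopic to the identity relative to the three branch points. Lifting the isotopy gives a homeomorphism of $\R^2$ that commutes with $G$. It maps each bubble to the corresponding model bubble and is conformal outside the bubbles. Composition with this map preserves quasi-periodicity, the values on the bubbles, and the Dirichlet integral in \eqref{eq:cap}.
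\end{proof}

\begin{lemma}\label{lem:ineq}
In every model crystal, $\mu_2^M>\mu_1^K$.
\end{lemma}

\begin{proof}
A function $U\in H^1_\alpha$ is described by $f_1=U|_{Y_1}$ and $f_2=(U\circ R_0)|_{Y_1}$, which we regard as functions of $\zeta$. Their traces on the unit circle, written in terms of the angle, are linked by
\begin{equation}\label{eq:glue}
f_1\Big(\frac{2\pi k}3+\varphi\Big)=e^{\iu\alpha\cdot n_k}f_2\Big(\frac{2\pi k}3-\varphi\Big),\qquad|\varphi|<\frac\pi3,
\end{equation}
where $(n_0,n_1,n_2)=(0,-l_2,-l_1)$. The three factors $e^{\iu\alpha\cdot n_k}$ are $1,-1,-1$ at $M$. At $K$ they are $\tau^{-k}$, with $\tau=e^{2\pi\iu/3}$.

Suppose that $f$ equals a constant $v$ on $|\zeta|=e^{-\ell}$ and has Fourier coefficients $\hat f_n$ on $|\zeta|=1$. Its Dirichlet integral over the annulus is at least
\begin{equation}\label{eq:ann}
2\pi\Big(\frac{|v-\hat f_0|^2}{\ell}+\sum_{n\ne0}|n|\coth(|n|\ell)\,|\hat f_n|^2\Big),
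\end{equation}
with equality when $f$ is harmonic.

\medskip\noindent\emph{Lower bound at $M$.} Take $\mathbf v=(1,1)$ in \eqref{eq:cap}. Let $\sigma=0$ on $I_0$ and $\sigma=3/2$ on $I_1\cup I_2$. Then $\hat\sigma_0=1$, and $|\hat\sigma_n|^2=27/(16\pi^2n^2)$ if $3\nmid n$. The other coefficients vanish. Let $b_j$ be the mean of $\sigma f_j$ over the unit circle. By \eqref{eq:ann} and the Cauchy--Schwarz inequality, the Dirichlet integral of $f_j$ is at least $2\pi|1-b_j|^2/(\ell+T)$, where
$$T=\sum_{n\ne0}\frac{|\hat\sigma_n|^2\tanh(|n|\ell)}{|n|}=\frac{27}{8\pi^2}\sum_{n\ge1,\ 3\nmid n}\frac{\tanh n\ell}{n^3}.$$
By \eqref{eq:glue}, $b_1+b_2=0$, so $|1-b_1|^2+|1-b_2|^2\ge2$. Since $|\mathbf v|^2=2$, we obtain
\begin{equation}\label{eq:M}
\mu_2^M\ge\frac{2\pi}{\ell+T}.
\end{equation}

\medskip\noindent\emph{Upper bound at $K$.} Take $\mathbf v=(1,0)$, and put $p(\varphi)=\frac\pi2|\cos(3\varphi/2)|$. For $t\in\R$, the traces $f_1=tp$ and $f_2=t\tau^kp$ on $I_k$ satisfy \eqref{eq:glue}. Their Fourier coefficients equal $tc_n$ for $n\equiv0$ and $n\equiv1$ modulo $3$, respectively, and vanish otherwise. Here
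$$c_n=\frac3{2\pi}\int_{-\pi/3}^{\pi/3}p(\varphi)\cos n\varphi\dx\varphi=\frac{9\cos(n\pi/3)}{9-4n^2}.$$
By \eqref{eq:ann}, the harmonic extensions have total energy $2\pi\big((1-t)^2/\ell+t^2S\big)$, where
$$S=\sum_{n\ge1}\varepsilon_n\,n\,c_n^2\coth n\ell ,$$
with $\varepsilon_n=2$ if $3\mid n$ and $\varepsilon_n=1$ otherwise. Minimising over $t$ gives
\begin{equation}\label{eq:K}
\mu_1^K\le\frac{2\pi}{\ell+1/S}.
\end{equation}

\medskip\noindent\emph{Comparison.} By \eqref{eq:M} and \eqref{eq:K}, it suffices to show that $ST<1$. Put $y=\tanh\ell\in(0,1)$. We have $c_1^2=0.81$ and
$$\sum_{n=2}^6\varepsilon_nnc_n^2=\frac{81}{98}+\frac23+\frac{81}{3025}+\frac{405}{33124}+\frac4{75}<1.586 .$$
Treating the multiples of $3$ separately, we bound the tail by
$$\sum_{n\ge7}\varepsilon_nnc_n^2\le\Big(\frac14+\frac23\Big)\int_6^\infty\frac{81x}{(4x^2-9)^2}\dx x=\frac{11}{160}.$$
So the sum over $n\ge2$ is less than $1.66$. Since $\coth n\ell\le\coth2\ell=(1+y^2)/(2y)$ for $n\ge2$, it follows that
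$$S\le\frac{1.64+0.83y^2}{y}.$$
For $T$, we use $\tanh n\ell\le\min\{ny,1\}$, together with $\sum_{3\nmid n}n^{-2}=4\pi^2/27$ and $\sum_{3\nmid n}n^{-3}<1.158$. This gives
$$T\le\frac y2\qquad\text{and}\qquad T\le0.342\,(y+0.158).$$
For $y\le0.6$, the first bound yields $ST<0.97$. For $0.6\le y<1$, the second yields
$$ST\le0.342\Big(1+\frac{0.158}y\Big)(1.64+0.83y^2).$$
The right-hand side is convex in $y$. It is less than $0.84$ at $y=0.6$ and less than $0.98$ at $y=1$. Hence $ST<1$ for all $\ell>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bubble}}

By Lemmas \ref{lem:conf} and \ref{lem:ineq}, the given crystal satisfies $\mu_2^M>\mu_1^K$. By (B1), $\omega_2^M>\omega_1^K=\omega^*$ for small $\delta$. Theorem \ref{thm:hex}(i) gives $\omega_1^\alpha<\omega^*$ for $\alpha\ne\pm K$. Lemma \ref{lem:gamma} and Theorem \ref{thm:band}(iv) give $\omega_2^\alpha>\omega^*$ for the same $\alpha$.

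Finally, $C^\alpha$ is the capacitance matrix of a mirror-symmetric crystal, by Lemma \ref{lem:conf}. So $\nabla_\alpha C_{12}^\alpha\ne0$ at $K$, and (B2) gives cones with non-zero slope. \qed

\begin{remark}
Fix $0<\delta<\delta_0$. By Theorem \ref{thm:hex}(iii), every sufficiently small $R$-invariant perturbation of the coefficients that splits the double eigenvalue at $K$ opens a complete bandgap. Some assumption on the contrast is necessary in Theorem \ref{thm:bubble}. A homogeneous medium has $\lambda_2(M)=\frac34\lambda_1(K)$, so the no-fold condition fails for all $R$-invariant media close to it.
\end{remark}

\section{Concluding remarks}\label{sec:conclusion}

We have located all critical points of the band structure of a real scalar planar medium, up to the top of its first band. Under three-fold symmetry, the no-fold condition at that energy and the existence of a first bandgap are decided by the eigenvalues at $K$ and $M$. For high-contrast bubbly honeycomb crystals, the no-fold condition always holds.

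Our method gives no information above $E_*$. In particular, it does not locate the bottom of the second band when the first bandgap is open, and it does not apply to Dirac cones between higher bands. It would also be interesting to determine, for a given bubble, the full range of contrasts for which $\omega_2^M>\omega_1^K$.

\end{document}
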